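\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{esint}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Bu}{\boldsymbol{u}}
\newcommand{\Bw}{\boldsymbol{w}}
\newcommand{\Bf}{\boldsymbol{f}}
\newcommand{\Bo}{\boldsymbol{\omega}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Partial regularity for steady compressible flows]
{Partial regularity for the steady compressible Navier-Stokes equations with arbitrary adiabatic exponent $\gamma>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

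\keywords{Compressible Navier-Stokes equations, steady solutions, large external forces, bounded density, partial regularity}
\subjclass[2020]{35Q30, 35B65, 76N10}

\begin{abstract}
We investigate the regularity of weak solutions to the steady isentropic Navier-Stokes equations in three dimensions, with bounded forces of arbitrary size. Lions \cite{Lions98} proved that the density is locally bounded when the adiabatic exponent satisfies $\gamma>3$, a condition which no ordinary gas fulfills. We treat the whole remaining range $1<\gamma\leq3$. For every suitable weak solution, the density is locally bounded and the velocity is H\"older continuous outside a closed set whose Hausdorff measure of dimension $\frac{3-\gamma}{\gamma+1}$ is zero. Vacuum is allowed, and the no-slip problem has such a solution for every force and every total mass. The proof carries the endpoint weighted estimate, the averaging over centers and the source flux of \cite{GLWX26,WangYang26} over to compressible flows, and couples them with an estimate for the level sets of the pressure.
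\end{abstract}

\maketitle

\section{Introduction and main results}

Steady isentropic flows of a viscous gas in an open set $\Omega\subset\R^3$ are governed by
\begin{equation}\label{CNS}
\div(\rho\Bu)=0,\qquad
\div(\rho\Bu\otimes\Bu)-\div\mathbb S+\nabla p=\rho\Bf,\qquad p=\rho^\gamma .
\end{equation}
Here $\rho\geq0$, $\Bu$ and $p$ stand for the density, the velocity and the pressure, $\Bf$ is a given force, and $\gamma>1$ is the adiabatic exponent. We write the viscous term by means of
\[
\mathbb S=\mu\nabla\Bu+(\mu+\lambda)(\div\Bu)I,\qquad \mu>0,\quad 2\mu+3\lambda>0,
\]
where $(\nabla\Bu)_{ij}=\partial_ju_i$. The effective viscous flux and the vorticity are
\[
G=p-\nu\div\Bu\quad\text{with }\nu=2\mu+\lambda,\qquad \Bo=\curl\Bu .
\]
General references for \eqref{CNS} are the monographs \cite{Lions98,NovotnyStraskraba04}.

\subsection{Finite energy solutions}
A pair $(\rho,\Bu)$ is a \emph{weak solution} in $\Omega$ if $\Bu\in W^{1,2}_{\rm loc}$, $\rho\geq0$, $p+\rho|\Bu|^2\in L^1_{\rm loc}$, and both \eqref{CNS} and the renormalized continuity equation
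\begin{equation}\label{eq:renorm}
\div(\beta(\rho)\Bu)+(\rho\beta'(\rho)-\beta(\rho))\div\Bu=0
\end{equation}
hold in distributions. In \eqref{eq:renorm}, $\beta$ is any function in $C^1([0,\infty))$ that is affine for large arguments.

Weak solutions for large forces were first constructed by Lions \cite{Lions98}, for $\gamma>\frac53$. This restriction was relaxed by combining the compactness method of \cite{FNP01} with weighted estimates for the pressure; see \cite{FGS05,PS05,BrezinaNovotny08,FSW12}. The full range $\gamma>1$ was reached by Jiang and Zhou \cite{JiangZhou11} for periodic flows, and by Plotnikov and Weigant \cite{PW15} for the no-slip problem.

\subsection{Boundedness of the density and partial regularity}

Much less is known about the regularity of these solutions. For $\gamma>3$, Lions \cite[Chapter 6]{Lions98} obtained
\begin{equation}\label{eq:Lions}
\rho\in L^\infty_{\rm loc},\qquad \Bu,\ G,\ \Bo\in W^{1,q}_{\rm loc}\quad\text{for all }q<\infty .
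\end{equation}
Smoothness cannot be expected, because of vacuum: for the constant force $\Bf=(0,0,1)$, a solution is given by $\Bu=0$ and $\rho=(\frac{\gamma-1}{\gamma}x_3)_+^{1/(\gamma-1)}$.

The role of the exponent $3$ is explained by scaling. Put
\[
b=\frac{\gamma-1}{\gamma+1},\qquad d=1-2b=\frac{3-\gamma}{\gamma+1}.
\]
For $x_0\in\R^3$ and $r>0$, the system \eqref{CNS} is preserved by
\begin{equation}\label{eq:scaling}
(\rho,\Bu,p,\Bf)(x)\mapsto
\bigl(r^{1-b}\rho,\ r^b\Bu,\ r^{1+b}p,\ r^{1+2b}\Bf\bigr)(x_0+rx),
\end{equation}
and the Dirichlet integral is multiplied by $r^{-d}$. The energy is therefore supercritical when $\gamma<3$. This includes monatomic gases ($\gamma=\frac53$) and air ($\gamma=\frac75$). For these exponents and large forces, to our knowledge, it was not known whether \eqref{eq:Lions} holds even on some nonempty open set.

We prove that it holds outside a set of dimension less than one. As in the incompressible theory of Caffarelli, Kohn and Nirenberg \cite{CKN82} and Struwe \cite{Struwe88}, we call a weak solution \emph{suitable} if it satisfies the local energy inequality
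\begin{equation}\label{eq:LEI}
\int\phi\,\mathbb S:\nabla\Bu
\leq\int\Bigl(\frac{\rho|\Bu|^2}{2}+\frac{\gamma p}{\gamma-1}\Bigr)\Bu\cdot\nabla\phi
-\int\mathbb S:(\Bu\otimes\nabla\phi)+\int\phi\rho\Bf\cdot\Bu
\end{equation}
for all $0\leq\phi\in C_c^\infty(\Omega)$. By Lemma \ref{lem:flux} below, these integrals converge for every weak solution. A point is \emph{regular} if $\rho$ is essentially bounded in a neighborhood of it. The remaining points form the \emph{singular set} $\Sigma$, which is relatively closed in $\Omega$. We write $\mathcal H^d$ for the $d$-dimensional Hausdorff measure.

\begin{theorem}\label{thm:main}
Let $1<\gamma\leq3$, $d=\frac{3-\gamma}{\gamma+1}$, and $\Bf\in L^\infty_{\rm loc}(\Omega)$.
\begin{itemize}
\item[(i)] Every suitable weak solution of \eqref{CNS} in $\Omega$ satisfies
\[
\mathcal H^d(\Sigma)=0,
\]
and \eqref{eq:Lions} holds in $\Omega\setminus\Sigma$.
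\item[(ii)] There is $\epsilon_*=\epsilon_*(\gamma,\mu,\lambda)>0$ such that a suitable weak solution is regular at each $x_0\in\Omega$ with
\begin{equation}\label{eq:criterion}
\limsup_{r\to0}\ r^{-d}\int_{B_r(x_0)}|\nabla\Bu|^2dx\leq\epsilon_*^2 .
\end{equation}
\item[(iii)] If $\Omega$ is a bounded smooth domain, $\Bf\in L^\infty(\Omega)$ and $M>0$, then \eqref{CNS} has a suitable weak solution with $\Bu\in W^{1,2}_0(\Omega)$ and $\int_\Omega\rho\,dx=M$.
\end{itemize}
\end{theorem}

\begin{remark}
One has $d=\frac12$ for monatomic gases and $d=\frac23$ for air. At $\gamma=3$ the singular set is empty. The criterion \eqref{eq:criterion} involves neither an upper nor a lower bound for the density. The proof also shows that $\Bu$ is unbounded near every point of $\Sigma$.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} concerns interior points only. It does not decide whether $\Sigma$ can be nonempty when $\gamma<3$.
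\end{remark}

\subsection{Main ideas of the proof}

Our starting point is the method used by Gui, Liu, Wang and Xie \cite{GLWX26}, following Wang and Yang \cite{WangYang26}, for incompressible steady flows in high dimensions $n$. They test the equation for the pressure with the endpoint weight $|x-y|^{4-n}$, which controls only part of the velocity. An average over the center $y$ then bounds the whole kinetic energy in balls of radius $r$ by a multiple of $r^{n-2}$. This is used to estimate a source flux, and the argument closes because the flux depends sublinearly on the head pressure. Weights below the endpoint go back to Frehse and R\r{u}\v{z}i\v{c}ka \cite{FR94}.

We apply this scheme to \eqref{CNS}, where $n=3$ and the weight is $|x-y|$, at every point and on every scale. It gives (Lemma \ref{lem:Morrey})
\begin{equation}\label{eq:introMorrey}
\int\frac{p}{|x-y|}\,dx\leq C\cK,\qquad \int_{B_r}\rho|\Bu|^2dx\leq C\cK r
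\end{equation}
locally, where $\cK$ depends only on the energy class norms and the force. Potential estimates for the pressure, and related monotonicity formulas, are familiar from the existence theory \cite{FGS05,PS05,BrezinaNovotny08}. What is new here is the passage from \eqref{eq:introMorrey} to regularity, which has three steps.

First, the two bounds in \eqref{eq:introMorrey} together control $\rho|\Bu|^{7/2}$ in $L^1$ for all $\gamma>1$ (Lemma \ref{lem:flux}). Hence the cubic term in \eqref{eq:LEI} is integrable, and it is of higher order for small solutions. The first bound, combined with H\"older's inequality, gives this only for $\gamma\geq\frac43$.

Second, we write the momentum equation as
\[
\nabla G+\mu\curl\Bo=-\div\mathbb F,\qquad
\mathbb F=\rho\Bu\otimes\Bu+\nabla(-\Delta)^{-1}(\rho\Bf).
\]
The source flux $\mathbb F$ is bounded in some $L^s$, $s>1$, in terms of $\cK^{1/\gamma}$. Thus it is sublinear in the pressure, and this allows us to leave the pressure out of \eqref{eq:criterion}.

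Third, we need decay on small balls. In contrast to \cite{CKN82,Lin98}, the system obtained by dropping the convective term is neither linear nor elliptic, and it has no smoothing effect on $\rho$. We use instead an estimate for $p$ on the sets $\{p>k\}$ (Lemma \ref{lem:level}). With $k$ proportional to $1/r$, it shows that the mean of $|\Bu|$ over $B_r$ grows at most like $\log(1/r)$, down to any prescribed scale if the solution is small enough. Since $b>0$, this is much slower than the critical rate $r^{-b}$.

\subsection{Organization of the paper}
Section \ref{sec:prelim} introduces the scale invariant quantities, estimates $G$ and the level sets of $p$, and gives a sufficient condition for \eqref{eq:Lions}. Section \ref{sec:apriori} is devoted to \eqref{eq:introMorrey} and its consequences. The decay estimate and Theorem \ref{thm:main} are proved in Section \ref{sec:proof}.

\section{Some preliminaries and estimates for the effective viscous flux}\label{sec:prelim}

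From now on $1<\gamma\leq3$, so that $0<b\leq\frac12$. Constants $C$ depend only on $\gamma,\mu,\lambda$, unless a further dependence is displayed. We write $B_r=B_r(0)$.

\subsection{Scale invariant quantities}
For $\overline{B_r(x_0)}\subset\Omega$, define
\begin{align*}
\cE(x_0,r)^2&=r^{-d}\int_{B_r(x_0)}\bigl(|\nabla\Bu|^2+r^{-2}|\Bu|^2\bigr)dx+r^{1+2b}\|\Bf\|_{L^\infty(B_r(x_0))},\\
\cP(x_0,r)&=r^{b-2}\int_{B_r(x_0)}\bigl(p+\rho|\Bu|^2\bigr)dx,\\
Y(x_0,r)&=\cE(x_0,r)+\cP(x_0,r).
\end{align*}
We omit $x_0$ when $x_0=0$. The symbols $\cE$, $\cP$, $Y$ without arguments refer to $B_1$. The map \eqref{eq:scaling} preserves weak and suitable weak solutions, and it turns the quantities on $B_r(x_0)$ into those on $B_1$. Every statement on $B_1$ below may therefore be applied on any ball. Note that
\begin{equation}\label{eq:trivial}
Y(x,\theta r)\leq\theta^{-2}Y(x_0,r)\qquad\text{if }B_{\theta r}(x)\subset B_r(x_0).
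\end{equation}

For $\Bw\in W^{1,2}$, let $\Bw_j(x)$ be the mean of $\Bw$ over $B_{2^{-j}}(x)$. Poincar\'e's inequality gives
\begin{equation}\label{eq:Poincare}
|\Bw_{j+1}(x)-\Bw_j(x)|^2\leq C2^j\int_{B_{2^{-j}}(x)}|\nabla\Bw|^2dy .
\end{equation}

\subsection{The effective viscous flux and the level sets of the pressure}
Several estimates use the momentum equation alone. So that they also apply to approximate solutions, we state them under the following hypothesis.
\begin{itemize}
\item[(H)] The functions $\rho\geq0$, $p\geq\rho^\gamma$ and $\Bu$ satisfy the second equation of \eqref{CNS} in distributions in $B_1$, and $\cE+\cP<\infty$.
\end{itemize}

\begin{lemma}[Decomposition of $G$ and $\Bo$]\label{lem:G}
Assume {\rm(H)}. Let $1<t<\infty$, and suppose that
\[
A_t:=\bigl\|\rho|\Bu|^2\bigr\|_{L^t(B_{1/2})}+\|\rho\Bf\|_{L^t(B_{1/2})}<\infty .
\]
Then $(G,\Bo)=(G',\Bo')+(G'',\Bo'')$ in $B_{1/3}$, where
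\[
\|(G',\Bo')\|_{L^\infty(B_{1/3})}\leq C(t)(\cE+\cP+A_t),\qquad
\|(G'',\Bo'')\|_{L^t(B_{1/3})}\leq C(t)A_t .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be the indicator function of $B_{1/2}$, and define the localized source flux
\[
\mathbb F=\chi\bigl(\rho\Bu\otimes\Bu+\nabla(-\Delta)^{-1}(\chi\rho\Bf)\bigr).
\]
The kernel of $\nabla(-\Delta)^{-1}$ is locally integrable, so $\|\mathbb F\|_{L^t(\R^3)}\leq CA_t$. Since $\div\mathbb S=\nu\nabla\div\Bu-\mu\curl\Bo$, we have
\begin{equation}\label{eq:Hodge}
\nabla G+\mu\curl\Bo=\rho\Bf-\div(\rho\Bu\otimes\Bu)=-\div\mathbb F\quad\text{in }B_{1/2}.
\end{equation}
Set
\[
G''=(-\Delta)^{-1}\div\div\mathbb F,\qquad \Bo''=-\mu^{-1}(-\Delta)^{-1}\curl\div\mathbb F .
\]
By the Calder\'on-Zygmund theorem, their norms in $L^t(\R^3)$ are at most $C(t)A_t$. The divergence and the curl of \eqref{eq:Hodge} show that $G'=G-G''$ and $\Bo'=\Bo-\Bo''$ are harmonic in $B_{1/2}$. Their norms in $L^1(B_{1/2})$ are at most $C(t)(\cE+\cP+A_t)$, and the mean value property completes the proof.
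\end{proof}

\begin{lemma}[Level sets of the pressure]\label{lem:level}
Let $(\rho,\Bu)$ be a weak solution in $\Omega$. For $k>0$ and $0\leq\eta\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:level}
\int_{\{p>k\}}\eta p\,dx\leq2\int_{\{|G|>k/2\}}\eta|G|\,dx+\frac{2\nu}{k}\int_{\{p>k\}}p|\Bu||\nabla\eta|\,dx .
\end{equation}
\end{lemma}

\begin{proof}
Put $\ell=k^{1/\gamma}$. Let $h:[0,\infty)\to[0,1]$ be continuous, zero on $[0,\ell]$, and equal to $1$ for large arguments. The function $\beta(\rho)=\rho\int_0^\rho h(\tau)\tau^{-2}d\tau$ is admissible in \eqref{eq:renorm}. It satisfies
\[
\rho\beta'(\rho)-\beta(\rho)=h(\rho),\qquad
0\leq\beta(\rho)\leq\frac\rho\ell\,\mathbf 1_{\{\rho>\ell\}}\leq\frac pk\,\mathbf 1_{\{p>k\}} .
\]
Since $\nu\div\Bu=p-G$, it follows that
\[
\int\eta h(\rho)(p-G)\,dx=\nu\int\beta(\rho)\Bu\cdot\nabla\eta\,dx\leq\frac\nu k\int_{\{p>k\}}p|\Bu||\nabla\eta|\,dx .
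\]
Let $h$ increase to the indicator function of $(\ell,\infty)$. On $\{p>k\}$ we have $G\leq\frac p2+|G|\mathbf 1_{\{|G|>k/2\}}$, and \eqref{eq:level} follows.
\end{proof}

The next lemma reduces regularity to integrability of the velocity. Its last step is the argument with high powers of the density from \cite{Lions98}.

\begin{lemma}[A sufficient condition for regularity]\label{lem:bootstrap}
Let $(\rho,\Bu)$ be a weak solution in an open set $U$, with $\Bf\in L^\infty_{\rm loc}(U)$. Then \eqref{eq:Lions} holds in $U$ in each of the following cases:
\begin{itemize}
\item[(a)] $p\in L^{t_0}_{\rm loc}(U)$ for some $t_0>1$, and $\Bu\in L^q_{\rm loc}(U)$ for all $q<\infty$;
\item[(b)] $\rho\in L^\infty_{\rm loc}(U)$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (b), $\rho|\Bu|^2\in L^3_{\rm loc}$. Lemma \ref{lem:G} gives $\div\Bu,\Bo\in L^3_{\rm loc}$. Since $\Delta\Bu=\nabla\div\Bu-\curl\Bo$, we get $\Bu\in W^{1,3}_{\rm loc}$, so that (a) holds. It remains to treat (a). Fix $0\leq\eta\in C_c^\infty(U)$.

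{\it Step 1.} Let $t_0<t<\min\{\gamma t_0,t_0+1\}$. Since $\rho\in L^{\gamma t_0}_{\rm loc}$, both $\rho|\Bu|^2$ and $\rho\Bf$ belong to $L^t_{\rm loc}$. Hence $G,\Bo\in L^t_{\rm loc}$ by Lemma \ref{lem:G}. Multiplying \eqref{eq:level} by $k^{t-2}$ and integrating over $k>1$ gives
\[
\int_{\{p>1\}}\eta(p^t-p)\leq C(t)\int\eta|G|^t+C(t)\int_{\{p>1\}}p^{\max\{1,t-1\}}(\log p)\,|\Bu||\nabla\eta| .
\]
The right-hand side is finite because $\max\{1,t-1\}<t_0$. Thus $p\in L^t_{\rm loc}$. By iteration, $p$, $G$ and $\Bo$ belong to $L^q_{\rm loc}$ for all $q<\infty$, and therefore $\Bu\in W^{1,q}_{\rm loc}$ for all $q<\infty$.

{\it Step 2.} By the continuity equation and \eqref{eq:Hodge},
\[
\nabla G+\mu\curl\Bo=\rho\Bf-\rho(\Bu\cdot\nabla)\Bu\in L^q_{\rm loc}.
\]
We take the divergence and the curl and use interior estimates for the Laplacian. This gives $G,\Bo\in W^{1,q}_{\rm loc}$ for all $q<\infty$. In particular,
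\[
L:=\|\eta G\|_{L^\infty}+3\nu\|\Bu\cdot\nabla\eta\|_{L^\infty}<\infty .
\]

{\it Step 3.} Let $N\geq3$ be an integer and $\alpha=\gamma(N-1)$. By Step 1 and dominated convergence, \eqref{eq:renorm} holds for $\beta(\rho)=\rho^\alpha=p^{N-1}$. Testing it with $\eta^N$, we find
\[
(\alpha-1)\int\eta^Np^{N-1}(p-G)\,dx=\nu N\int(\eta p)^{N-1}\Bu\cdot\nabla\eta\,dx .
\]
Since $N\leq3(\alpha-1)$, this implies $\int(\eta p)^N\leq L\int(\eta p)^{N-1}$. H\"older's inequality then gives $\|\eta p\|_{L^N}\leq L|\supp\eta|^{1/N}$. Letting $N\to\infty$, we conclude that $\eta p\leq L$.
\end{proof}

\section{A priori estimates for the weighted energy and the source flux}\label{sec:apriori}

The estimates of this section require no smallness. They are expressed through
\[
\cK:=\cE+\cP+\cP^{1/\gamma}\cE^2 .
\]
The first lemma is the compressible counterpart of \cite[Lemma 3.1]{GLWX26}. In three dimensions the endpoint weight is convex. It therefore controls the part of $\Bu$ orthogonal to $x-y$, instead of the radial part, and the pressure appears with a favorable sign.

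\begin{lemma}[Endpoint weighted estimate and Morrey bound]\label{lem:Morrey}
Assume {\rm(H)}. For all $y,z\in\R^3$ and $r>0$,
\begin{align}
\int_{B_{1/2}}\frac{p}{|x-y|}\,dx&\leq C\cK,\label{eq:potential}\\
\int_{B_{1/2}\cap B_r(z)}\bigl(p+\rho|\Bu|^2\bigr)dx&\leq C\cK r.\label{eq:Morrey}
\end{align}
\end{lemma}

\begin{proof}
Fix $\zeta\in C_c^\infty(B_1)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B_{1/2}$. Let $\psi_\varepsilon(x)=(|x-y|^2+\varepsilon^2)^{1/2}$. Then
\[
|\nabla\psi_\varepsilon|\leq1,\qquad
0\leq\nabla^2\psi_\varepsilon=\frac{I-\nabla\psi_\varepsilon\otimes\nabla\psi_\varepsilon}{\psi_\varepsilon}\leq\frac{I}{|x-y|}.
\]
Write $\mathbb T=\rho\Bu\otimes\Bu+pI$. The momentum equation, tested with $\zeta\nabla\psi_\varepsilon$, reads
\[
\int\zeta\,\mathbb T:\nabla^2\psi_\varepsilon
=-\int\mathbb T:(\nabla\psi_\varepsilon\otimes\nabla\zeta)
+\int\mathbb S:\nabla(\zeta\nabla\psi_\varepsilon)
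-\int\zeta\rho\Bf\cdot\nabla\psi_\varepsilon .
\]
The function $|x-y|^{-1}$ is bounded in $L^2(B_1)$ uniformly in $y$. The three terms on the right are therefore at most $C\cP$, $C\cE$ and $C\cP^{1/\gamma}\cE^2$, respectively. The integrand on the left is nonnegative, so Fatou's lemma yields
\begin{equation}\label{eq:directional}
\int_{B_{1/2}}\Bigl(\frac{2p}{|x-y|}+\frac{\rho\,|\Bu\times(x-y)|^2}{|x-y|^3}\Bigr)dx\leq C\cK .
\end{equation}
This proves \eqref{eq:potential}, and with $y=z$ also the bound for $p$ in \eqref{eq:Morrey}.

Next we integrate \eqref{eq:directional} over the centers $y\in B_{2r}(z)$. This ball contains $B_r(x)$ whenever $x\in B_r(z)$, and
\[
\int_{B_r(x)}\frac{|\Bu(x)\times(x-y)|^2}{|x-y|^3}\,dy=\frac{4\pi}{3}r^2|\Bu(x)|^2 .
\]
By Tonelli's theorem, $r^2\int_{B_{1/2}\cap B_r(z)}\rho|\Bu|^2dx\leq C\cK r^3$. This completes the proof of \eqref{eq:Morrey}.
\end{proof}

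We now estimate the source flux and the energy flux. Set
\[
s=\frac{3\gamma}{\gamma+2},\qquad\text{so that}\quad 1<s<\min\{\gamma,2\}.
\]

\begin{lemma}[Estimates for the source flux and the energy flux]\label{lem:flux}
Assume {\rm(H)}. Then
\begin{align}
\int_{B_{1/2}}p|\Bu|^2dx&\leq C\cK\cE^2,\label{eq:pu2}\\
A_s&\leq C\cK^{1/\gamma}\cE^2,\label{eq:As}\\
\|p\|_{L^s(B_{1/3})}&\leq C\bigl(\cK+\cK^{1/\gamma}\cE^2\bigr),\label{eq:pLs}\\
\int_{B_{1/2}}\rho|\Bu|^{7/2}dx&\leq C\bigl(\cK+\cK^{1/\gamma}\cE^2\bigr)\cE^{3/2}.\label{eq:72}
\end{align}
\end{lemma}

\begin{proof}
Let $\Bw=\zeta\Bu$, with $\zeta$ as in the previous proof. Then $\Bw=\Bu$ on $B_{1/2}$ and $\|\Bw\|_{W^{1,2}(\R^3)}\leq C\cE$.

{\it Step 1.} Estimate \eqref{eq:pu2} is a classical consequence of \eqref{eq:potential}, and we recall why. Let $V=\min\{p,k\}\mathbf 1_{B_{1/2}}$, which we may assume to be nonzero, and let $W=(-\Delta)^{-1}V$. Then $W\in C^1(\R^3)$ and $0<W\leq C\cK$. Moreover,
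\[
\int\frac{V}{W}|\Bw|^2=\int\nabla W\cdot\nabla\frac{|\Bw|^2}{W}
\leq\int\Bigl(2|\Bw||\nabla\Bw|\frac{|\nabla W|}{W}-|\Bw|^2\frac{|\nabla W|^2}{W^2}\Bigr)\leq\int|\nabla\Bw|^2 .
\]
Letting $k\to\infty$ proves \eqref{eq:pu2}.

Next, $\rho|\Bu|^2\leq(p|\Bu|^2)^{1/\gamma}|\Bu|^{2-2/\gamma}$ and $\frac1s=\frac1\gamma+\frac16(2-\frac2\gamma)$. Hence
\[
\bigl\|\rho|\Bu|^2\bigr\|_{L^s(B_{1/2})}\leq(C\cK\cE^2)^{1/\gamma}\|\Bw\|_{L^6}^{2-2/\gamma}\leq C\cK^{1/\gamma}\cE^2 .
\]
Since $s<\gamma$, we also have $\|\rho\Bf\|_{L^s(B_{1/2})}\leq C\cP^{1/\gamma}\cE^2$. This proves \eqref{eq:As}. Then \eqref{eq:pLs} follows from Lemma \ref{lem:G}, because $p=G+\nu\div\Bu$ and $s<2$.

{\it Step 2.} Suppose that a measure $m$ satisfies $m(B_r(z))\leq Lr^{1+\kappa}$ for all $z$ and $r$, where $\kappa\geq0$. By \eqref{eq:Poincare} and Tonelli's theorem,
\begin{equation}\label{eq:trace}
\int|\Bw_{j+1}-\Bw_j|^2dm\leq C2^j\int|\nabla\Bw(y)|^2m(B_{2^{-j}}(y))\,dy\leq CL2^{-j\kappa}\cE^2 .
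\end{equation}
We apply this to two measures.

The first is the kinetic energy $d\sigma=\rho|\Bu|^2\mathbf 1_{B_{1/2}}dx$. By \eqref{eq:Morrey} we can take $L=C\cK$ and $\kappa=0$. The total mass of $\sigma$ is at most $\cK$, and $|\Bw_0|\leq C\cE$. Summing the increments with $0\leq j<N$ in $L^2(\sigma)$, we obtain
\begin{equation}\label{eq:low}
\int|\Bw_N|^2d\sigma\leq C(N+1)^2\cK\cE^2\qquad\text{for all integers }N\geq0 .
\end{equation}

The second is the mass $dm=\rho\mathbf 1_{B_{1/2}}dx$. By \eqref{eq:Morrey} and H\"older's inequality,
\[
m(B_r(z))\leq C(\cK r)^{1/\gamma}r^{3-3/\gamma}=C\cK^{1/\gamma}r^{1+\kappa},\qquad\kappa=2-\frac2\gamma>0 .
\]
Since $\Bw_j\to\Bu$ almost everywhere in $B_{1/2}$, summing the increments with $j\geq N$ gives
\begin{equation}\label{eq:high}
\int_{B_{1/2}}\rho|\Bu-\Bw_N|^2dx\leq C2^{-N\kappa}\cK^{1/\gamma}\cE^2 .
\end{equation}

{\it Step 3.} We may assume that $\cE>0$. Let $\Lambda\geq1$. At a point where $|\Bu|>2\Lambda\cE$, either $|\Bw_N|>\Lambda\cE$ or $|\Bu|\leq2|\Bu-\Bw_N|$. Therefore
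\begin{align*}
\sigma(\{|\Bu|>2\Lambda\cE\})
&\leq\frac{1}{\Lambda^2\cE^2}\int|\Bw_N|^2d\sigma+4\int_{B_{1/2}}\rho|\Bu-\Bw_N|^2dx\\
&\leq C(N+1)^2\Lambda^{-2}\cK+C2^{-N\kappa}\cK^{1/\gamma}\cE^2,
\end{align*}
by \eqref{eq:low} and \eqref{eq:high}. Taking the smallest $N\geq0$ with $2^{-N\kappa}\leq\Lambda^{-2}$, we arrive at
\[
\sigma(\{|\Bu|>2\Lambda\cE\})\leq C\bigl(\cK+\cK^{1/\gamma}\cE^2\bigr)\frac{(1+\log\Lambda)^2}{\Lambda^2}.
\]
The right-hand side is integrable against $\Lambda^{1/2}d\Lambda$ on $(1,\infty)$. For $\Lambda<1$, the left-hand side is at most $\cK$. The layer cake formula for $\int|\Bu|^{3/2}d\sigma$ now gives \eqref{eq:72}.
\end{proof}

If $Y\leq1$, then $\cK\leq2Y$, and Lemma \ref{lem:flux} implies
\begin{equation}\label{eq:small}
A_s\leq CY^2,\qquad\int_{B_{1/2}}p|\Bu|^2dx\leq CY^3,\qquad\int_{B_{1/2}}\rho|\Bu|^{7/2}dx\leq CY^{5/2}.
\end{equation}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

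Parts (i) and (ii) of the theorem rest on the following criterion at a single scale.

\begin{pro}[$\epsilon$-regularity]\label{pro:eps}
There is $\epsilon_0=\epsilon_0(\gamma,\mu,\lambda)>0$ with the following property. If a suitable weak solution satisfies $Y(x_0,r)\leq\epsilon_0$, then \eqref{eq:Lions} holds in $B_{r/2}(x_0)$.
\end{pro}

We prepare its proof with two lemmas, in which $(\rho,\Bu)$ is a suitable weak solution near $\overline{B_1}$. They involve the weaker quantity
\[
Z(r)=r^{b-3}\int_{B_r}|\Bu|\,dx+\cP(r)+r^{\frac12+b}\|\Bf\|_{L^\infty(B_r)}^{1/2},
\]
which is also scale invariant. The first lemma is the only place where \eqref{eq:LEI} is used.

\begin{lemma}[Energy estimate]\label{lem:energy}
There is $\epsilon_1\in(0,1)$ such that $Y(1)\leq\epsilon_1$ implies
\[
Y(\tfrac14)\leq\tfrac14Y(1)+CZ(1).
\]
\end{lemma}

\begin{proof}
Write $Z=Z(1)$. In \eqref{eq:LEI} take $\phi=\xi^2$, where $\xi\in C_c^\infty(B_{1/2})$ equals $1$ on $B_{1/4}$. Since $\mathbb S:\nabla\Bu\geq\mu|\nabla\Bu|^2$, Young's inequality gives
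\[
\cE(\tfrac14)^2\leq C\int_{B_{1/2}}\bigl(|\Bu|^2+p|\Bu|+\rho|\Bu|^3+\rho|\Bf||\Bu|\bigr)dx+CZ^2 .
\]
We estimate the four integrals over $B_{1/2}$ by H\"older's inequality and \eqref{eq:small}:
\begin{align*}
\int|\Bu|^2&\leq\|\Bu\|_{L^1}^{4/5}\|\Bu\|_{L^6}^{6/5}\leq CZ^{4/5}Y^{6/5},\\
\int p|\Bu|&\leq\Bigl(\int p\Bigr)^{1/2}\Bigl(\int p|\Bu|^2\Bigr)^{1/2}\leq CZ^{1/2}Y^{3/2},\\
\int\rho|\Bu|^3&\leq\Bigl(\int\rho|\Bu|^2\Bigr)^{1/3}\Bigl(\int\rho|\Bu|^{7/2}\Bigr)^{2/3}\leq CY^{7/3},\\
\int\rho|\Bf||\Bu|&\leq Y^2\Bigl(\int\rho\Bigr)^{1/2}\Bigl(\int\rho|\Bu|^2\Bigr)^{1/2}\leq CY^3 .
\end{align*}
Hence $\cE(\frac14)^2\leq(\frac1{32}+C\epsilon_1^{1/3})Y^2+CZ^2$. Choose $\epsilon_1$ so that the coefficient of $Y^2$ is at most $\frac1{16}$. Since $\cP(\frac14)\leq16Z$, the lemma follows.
\end{proof}

\begin{lemma}[Decay of $Z$]\label{lem:Z}
Let $0<\theta<1$ and $Y(1)\leq\theta^2$. Then
\[
Z(r)\leq Cr^b\log(2/r)\,Y(1)\qquad\text{for }\theta\leq r\leq1,
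\]
with $C$ independent of $\theta$.
\end{lemma}

\begin{proof}
We may assume that $Y>0$.

{\it Step 1.} Put $g=|\div\Bu|+|\Bo|$. We claim that
\begin{equation}\label{eq:r2}
\int_{B_r}\bigl(p+\rho|\Bu|^2+g\bigr)dx\leq CYr^2\qquad\text{for }\theta\leq r\leq1 .
\end{equation}
This is clear for $r\geq\frac14$, so let $\theta\leq r<\frac14$. By Lemma \ref{lem:G} and \eqref{eq:small},
\begin{equation}\label{eq:split}
\|(G',\Bo')\|_{L^\infty(B_{1/3})}\leq C_1Y,\qquad\|(G'',\Bo'')\|_{L^1(B_{1/3})}\leq CY^2 .
\end{equation}
Take $k=4C_1Y/r$. At points of $B_{1/3}$ where $|G|>k/2$, we have $|G'|\leq|G|/2$, and so $|G|\leq2|G''|$. We apply Lemma \ref{lem:level} with $\eta=\xi^2$, where $\xi\in C_c^\infty(B_{1/3})$ equals $1$ on $B_{1/4}$. For $X=\int_{\{p>k\}}\xi^2p\,dx$, it gives
\[
X\leq CY^2+\frac CkX^{1/2}\Bigl(\int_{B_{1/2}}p|\Bu|^2dx\Bigr)^{1/2}.
\]
By \eqref{eq:small} and $Y\leq r^2$, it follows that $X\leq CY^2+Ck^{-2}Y^3\leq CYr^2$. Consequently,
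\[
\int_{B_r}p\,dx\leq k|B_r|+X\leq CYr^2 .
\]
Moreover, \eqref{eq:split} and \eqref{eq:small} give
\[
\int_{B_r}\bigl(|G|+|\Bo|+\rho|\Bu|^2\bigr)dx\leq C(Yr^3+Y^2)\leq CYr^2 .
\]
Since $\nu\div\Bu=p-G$, this proves \eqref{eq:r2}.

{\it Step 2.} By \eqref{eq:r2}, $\cP(r)\leq Cr^bY$, and the force term in $Z(r)$ is at most $r^bY$. It remains to estimate the mean of $|\Bu|$ over $B_r$, and again we may assume that $r<\frac14$. Let $\zeta\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$. The identity
\[
\zeta\Bu=\curl(-\Delta)^{-1}\curl(\zeta\Bu)-\nabla(-\Delta)^{-1}\div(\zeta\Bu)
\]
shows that
\[
|\Bu(x)|\leq C\int_{B_1}\frac{g(y)}{|x-y|^2}\,dy+CY\qquad\text{for almost every }x\in B_{1/4}.
\]
The mean of $|x-y|^{-2}$ over $x\in B_r$ is at most $C(r+|y|)^{-2}$. Hence
\[
\fint_{B_r}|\Bu|\,dx\leq C\int_{B_1}\frac{g(y)}{(r+|y|)^2}\,dy+CY\leq CY\log(2/r).
\]
In the last step we used \eqref{eq:r2} on $B_r$ and on each dyadic annulus between the radii $r$ and $1$.
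\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:eps}]
{\it Step 1.} We show that for every $a\in(0,b)$ there are $\theta_a,\delta_a\in(0,1)$ such that
\begin{equation}\label{eq:decay}
Y(x,r)\leq\delta_a\quad\Longrightarrow\quad Y(x,\theta_ar)\leq\theta_a^{\,a}\,Y(x,r).
\end{equation}
By scaling, take $x=0$ and $r=1$. Let $\theta=4^{-N}$, and suppose that $Y(1)\leq\epsilon_1\theta^2$. By \eqref{eq:trivial}, the numbers $y_j=Y(4^{-j})$ satisfy $y_j\leq\epsilon_1$ for $0\leq j\leq N$. Lemma \ref{lem:energy} on $B_{4^{-j}}$, together with Lemma \ref{lem:Z}, gives
\[
y_{j+1}\leq\tfrac14y_j+C(j+1)4^{-jb}y_0,\qquad0\leq j<N .
\]
Since $b\leq\frac12$, iteration yields $y_N\leq C_2(N+1)4^{-Nb}y_0$, with $C_2$ independent of $N$. Fix $N\geq1$ with $C_2(N+1)\leq4^{N(b-a)}$. Then \eqref{eq:decay} holds with $\theta_a=4^{-N}$ and $\delta_a=\epsilon_1\theta_a^2$.

{\it Step 2.} Set $\epsilon_0=\frac14\delta_{b/2}$. By scaling, assume that $Y(0,1)\leq\epsilon_0$. For $x\in B_{1/2}$, \eqref{eq:trivial} gives $Y(x,\frac12)\leq\delta_{b/2}$. We iterate \eqref{eq:decay} with $a=\frac b2$, and use \eqref{eq:trivial} for the intermediate radii. This shows that $Y(x,r)\to0$ as $r\to0$, uniformly in $x\in B_{1/2}$.

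For any $a\in(0,b)$, we can therefore iterate \eqref{eq:decay} from a radius that is independent of $x$. We obtain $Y(x,r)\leq C(a)r^a$. In particular,
\begin{equation}\label{eq:subcritical}
\frac1r\int_{B_r(x)}|\nabla\Bu|^2dy\leq C(a)r^{-2(b-a)},\qquad x\in B_{1/2},\quad0<r\leq\tfrac12 .
\end{equation}

{\it Step 3.} Let $\Bu_j(x)$ be the mean of $\Bu$ over $B_{2^{-j}}(x)$, where $j\geq1$. By \eqref{eq:Poincare}, \eqref{eq:subcritical} and Tonelli's theorem,
\[
\|\Bu_{j+1}-\Bu_j\|_{L^\infty(B_{1/2})}\leq C(a)2^{j(b-a)},\qquad
\|\Bu_{j+1}-\Bu_j\|_{L^2(B_{1/2})}\leq C2^{-j}.
\]
Given $2<q<\infty$, choose $a$ with $b-a<2/q$. By interpolation, the differences $\Bu_{j+1}-\Bu_j$ are summable in $L^q(B_{1/2})$. As $\Bu_1$ is bounded, $\Bu\in L^q(B_{1/2})$ for all $q<\infty$. Since $p\in L^s_{\rm loc}$ by \eqref{eq:pLs}, Lemma \ref{lem:bootstrap}(a) completes the proof.
\end{proof}

For part (iii) we use the construction of Plotnikov and Weigant. The approximate solutions in it are those of Lions \cite{Lions98}.

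\begin{lemma}[\cite{PW15}]\label{lem:PW}
Let $\Omega$ be a bounded smooth domain, $\gamma>1$, $\Bf\in L^\infty(\Omega)$ and $M>0$. Along a sequence $\delta\to0$, there are weak solutions $(\rho_\delta,\Bu_\delta)\in L^8(\Omega)\times W^{1,2}_0(\Omega)$ of \eqref{CNS} with the modified pressure $p_\delta=\rho_\delta^\gamma+\delta\rho_\delta^4$, such that $p_\delta+\rho_\delta|\Bu_\delta|^2$ is bounded in $L^1(\Omega)$ and
\[
\Bu_\delta\rightharpoonup\Bu\ \text{ in }W^{1,2}_0(\Omega),\qquad\rho_\delta\to\rho\ \text{ in }L^1(\Omega).
\]
The limit $(\rho,\Bu)$ is a weak solution of \eqref{CNS} with total mass $M$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
{\it Step 1. Proof of {\rm(ii)}.} Assume \eqref{eq:criterion} with $x_0=0$. For large $j$, let $a_j=2^{-jb}|\Bu_j(0)|$. By \eqref{eq:Poincare},
\[
a_{j+1}\leq2^{-b}a_j+C\Bigl(2^{jd}\int_{B_{2^{-j}}}|\nabla\Bu|^2dx\Bigr)^{1/2}.
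\]
Since $b>0$, we get $\limsup_ja_j\leq C\epsilon_*$. Poincar\'e's inequality and the local boundedness of $\Bf$ then imply
\begin{equation}\label{eq:Esmall}
\limsup_{r\to0}\cE(r)\leq C\epsilon_* .
\end{equation}

We next show that $\cP(r)$ becomes small, however large it is at first. Consider a solution on $B_1$ with $\cE\leq1$. Then $\cK\leq2(1+\cP)$, and \eqref{eq:As} gives $A_s\leq C(1+\cP)\cE^2$. For $0<\theta\leq\frac13$, Lemma \ref{lem:G} and the identity $p=G'+G''+\nu\div\Bu$ yield
\[
\int_{B_\theta}\bigl(p+\rho|\Bu|^2\bigr)dx\leq C\theta^3\cP+C(\cE+A_s).
\]
After scaling, we conclude that whenever $\cE(r)\leq1$,
\[
\cP(\theta r)\leq C_3\bigl(\theta+\theta^{-2}\cE(r)^2\bigr)\cP(r)+C_3\theta^{-2}\cE(r).
\]
Fix $\theta$ with $C_3\theta\leq\frac14$. If $\epsilon_*$ is small, then \eqref{eq:Esmall} provides $r_0>0$ such that
\[
\cP(\theta r)\leq\tfrac12\cP(r)+C\epsilon_*\qquad\text{for }0<r\leq r_0 .
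\]
Iterating, we obtain $\limsup_jY(\theta^jr_0)\leq C_4\epsilon_*$. If also $C_4\epsilon_*<\epsilon_0$, then Proposition \ref{pro:eps} shows that the origin is regular.

{\it Step 2. Proof of {\rm(i)}.} By (ii), $\Sigma$ is contained in the set of points $x_0$ at which
\[
\limsup_{r\to0}\ r^{-d}\int_{B_r(x_0)}|\nabla\Bu|^2dx>0 .
\]
Because $|\nabla\Bu|^2$ is locally integrable and $0\leq d<3$, this set has zero $\mathcal H^d$ measure \cite[Section 2.4.3]{EvansGariepy92}. Lemma \ref{lem:bootstrap}(b) gives \eqref{eq:Lions} in $\Omega\setminus\Sigma$.

{\it Step 3. Proof of {\rm(iii)}.} We verify \eqref{eq:LEI} for the solution in Lemma \ref{lem:PW}. Let $0\leq\phi\in C_c^\infty(\Omega)$. Since $\rho_\delta\in L^8$, both $p_\delta$ and $\rho_\delta|\Bu_\delta|^2$ lie in $L^2$. Thus $\phi\Bu_\delta$ is an admissible test function in the momentum equation.

Moreover, $\rho_\delta\Bu_\delta\in L^3$ is divergence free and $\phi|\Bu_\delta|^2\in W^{1,3/2}_0$. By dominated convergence, \eqref{eq:renorm} holds for $\beta(\rho)=\rho^\alpha$ with $\alpha\in\{\gamma,4\}$. Hence
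\[
\int\rho_\delta\Bu_\delta\cdot\nabla\bigl(\phi|\Bu_\delta|^2\bigr)=0,\qquad
(\alpha-1)\int\phi\rho_\delta^\alpha\div\Bu_\delta=\int\rho_\delta^\alpha\Bu_\delta\cdot\nabla\phi .
\]
These identities lead to
\begin{equation}\label{eq:LEdelta}
\begin{aligned}
\int\phi\,\mathbb S_\delta:\nabla\Bu_\delta
={}&\int\Bigl(\frac{\rho_\delta|\Bu_\delta|^2}{2}+\frac{\gamma\rho_\delta^\gamma}{\gamma-1}+\frac{4\delta\rho_\delta^4}{3}\Bigr)\Bu_\delta\cdot\nabla\phi\\
&-\int\mathbb S_\delta:(\Bu_\delta\otimes\nabla\phi)+\int\phi\rho_\delta\Bf\cdot\Bu_\delta .
\end{aligned}
\end{equation}

After the scaling \eqref{eq:scaling}, the triples $(\rho_\delta,\Bu_\delta,p_\delta)$ satisfy (H) on every ball compactly contained in $\Omega$, with $\cE+\cP$ bounded independently of $\delta$. We apply Lemma \ref{lem:flux} and cover $\supp\phi$ by finitely many balls. It follows that on $\supp\phi$ the functions $p_\delta|\Bu_\delta|^2$ and $\rho_\delta|\Bu_\delta|^{7/2}$ are bounded in $L^1$, and $p_\delta$ is bounded in $L^s$. Now
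\[
p_\delta|\Bu_\delta|=p_\delta^{1/2}\bigl(p_\delta|\Bu_\delta|^2\bigr)^{1/2},\qquad
\rho_\delta|\Bu_\delta|^3=\rho_\delta^{1/7}\bigl(\rho_\delta|\Bu_\delta|^{7/2}\bigr)^{6/7},
\]
and $\rho_\delta|\Bu_\delta|\leq\rho_\delta+\rho_\delta|\Bu_\delta|^3$. By H\"older's inequality, these three functions are bounded in $L^q(\supp\phi)$ for some $q>1$.

Along a subsequence, $(\rho_\delta,\Bu_\delta)\to(\rho,\Bu)$ almost everywhere, and hence $\delta\rho_\delta^4\to0$ almost everywhere. Vitali's theorem shows that the first and third integrals on the right of \eqref{eq:LEdelta} converge to the corresponding terms of \eqref{eq:LEI}. So does the second, because $\Bu_\delta\to\Bu$ strongly in $L^2$. The left-hand side is a nonnegative quadratic form in $\nabla\Bu_\delta$, so it is weakly lower semicontinuous. This proves \eqref{eq:LEI}, and the proof of Theorem \ref{thm:main} is complete.
\end{proof}

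\end{document}
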